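# Sharp Moment Inequalities Beyond the Decoupling Exponent for Smooth Convex Hypersurfaces

Claude

*Autonomous unpublished manuscript*

## (0). Summary

Fix a compact $C^\infty$ hypersurface $S\subset\mathbb R^n$ whose second fundamental form is positive definite. For real $D\ge1$ put $\mathcal E=\mathbb Z^n\cap DS$. For a finite set $X\subset\mathbb Z^n$, let $K_p(X)$ be the best constant in
$$
\Big\|\sum_{z\in X}a_ze^{2\pi ix\cdot z}\Big\|_{L^p(\mathbb T^n)}\le K_p(X)\Big(\sum|a_z|^2\Big)^{1/2}.\tag{0.1}
$$
Bourgain [B] showed that $K_p(\mathcal E)\ll D^\varepsilon$ for $p\le\frac{2n}{n-1}$. Bourgain and Demeter [B-D] extended this to
$$
K_p(\mathcal E)\ll_\varepsilon D^\varepsilon\qquad\text{for } p\le p_c=\frac{2(n+1)}{n-1}.\tag{0.2}
$$
For general $S$ this range cannot be enlarged, and the remaining question about exponents is how fast $K_p(\mathcal E)$ can grow when $p>p_c$.

We answer it outside an interval of $p$ of length $O(1/n)$. **The main result is that, for every such $S$ and every $n\ge6$,**
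$$
K_p(\mathcal E)\ll_\varepsilon D^{\frac{n-2}2-\frac np+\varepsilon}\qquad\text{for } p\ge\frac{2(n+43)}{n-1}.\tag{0.3}
$$
The exponent is optimal. The case $p=\infty$ is proved for **every $n\ge4$**, and reads
$$
|\mathbb Z^n\cap DS|\ll_\varepsilon D^{n-2+\varepsilon}.\tag{0.4}
$$
This exponent is also optimal. The problem of determining it goes back to Schmidt [S].

For $n\ge5$ we show that only quadrics can come close to (0.4). All but $O(D^{n-2-\frac1{21}+\varepsilon})$ points of $\mathcal E$ lie on $O(D^\varepsilon)$ quadrics.

Up to the factor $D^\varepsilon$, inequality (0.3) is the bound stated as conjecture (0.8) in [B] for the round sphere. For the sphere it is known when $n\ge4$ and $p\ge\frac{2(n-1)}{n-3}$ [B-D]. Pezzi [Pe] removed the $\varepsilon$ for $n\geq 5$ and $p>\frac{2n}{n-4}$. These results depend on the explicit equation of the sphere. Recent work of Wan and Yang [W-Y], and of Wei [W] for the paraboloid, concerns the loss in (0.2) for $p\le p_c$.

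For general $S$ and $p>p_c$, the best bound I know comes from interpolating (0.2) with a count $|\mathcal E|\ll D^{n-2+\beta_n}$. Andrews [A] gives $\beta_n=\frac2{n+1}$, and exponential sum methods give a smaller positive $\beta_n$ of the same order (see [G]). Such a count does not yield (0.3) for any $p$.

The examples at the end of §4 suggest that the complete answer, for all $n$ and $p$, is
$$
K_p(\mathcal E)\ll_\varepsilon D^\varepsilon\Big(1+D^{\frac{n-1}4(1-\frac{p_c}p)}+D^{\frac{n-2}2-\frac np}\Big).\tag{0.5}
$$
We do not prove (0.5) in full. In the interval $p_c<p<\frac{2(n+43)}{n-1}$, and for finite $p>p_c$ when $n=4,5$, we improve the earlier exponent without reaching (0.5). We obtain nothing new for $n\le3$.

The proof uses the determinant method of Bombieri and Pila [B-P] and its congruence form due to Heath-Brown [HB]. Several further ideas are borrowed.

- The gain from the height of an equation is due to Ellenberg and Venkatesh [E-V].
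- The comparison of many composite moduli is due to Salberger [Sa1]. Lemma 5 is a probabilistic version of it.
- Salberger [Sa2] also used the high order of vanishing of polynomials on cubic surfaces. Lemma 3 gives an estimate of this kind in every dimension.
- Lemma 7 adapts the averaging argument of [E-M-M] and [B-G-H-M] so that it is uniform in the quadratic form.

## (1). Known Estimates and Conventions

Two substantial results are quoted. The first is (0.2). Combined with $K_\infty(X)=|X|^{1/2}$, it gives
$$
K_p(X)\ll D^\varepsilon|X|^{\frac12(1-\frac{p_c}p)}\qquad(X\subset\mathcal E,\ p\ge p_c).\tag{1.1}
$$
The second is the theorem of [B-P] and [P]. Throughout, a *variety* is an irreducible algebraic subset of a complex affine space. A variety in $\mathbb C^m$ of dimension $j\ge1$ and degree $k$ has
$$
O_{m,k,\varepsilon}\big(B^{j-1+\frac1k+\varepsilon}\big)\tag{1.2}
$$
integer points in $[-B,B]^m$, uniformly in its coefficients.

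We fix $\varepsilon=1/L$ with $L\ge27$ an integer, and take $D$ large. "Bounded" means bounded in terms of $S$ and $\varepsilon$. In exponents, the constant in $O(\varepsilon)$ depends only on $n$.

We use Bézout's theorem and elimination theory in the usual way. Components, intersections and projections of sets of bounded degree are described by boundedly many polynomials of bounded degree. An algebraic set of dimension $j$ and bounded degree has $O(B^j)$ integer points in $[-B,B]^m$. In particular, a nonzero polynomial of bounded degree is nonzero at some bounded integer point.

A subset of a variety $Z$ is *$d$-thin in $Z$* if some polynomial of degree at most $d$ vanishes on it but not on $Z$. It is *thin* if $d$ is bounded. If $Z$ is not defined over $\mathbb Q$, its rational points lie on a conjugate $Z'\ne Z$, so they are $(\deg Z)$-thin.

We call $Z$ a *cylinder* if $Z+\mathbb Cw=Z$ for some real $w\ne0$. A *quadric* is a variety of degree 2, hence a hypersurface in its affine span. If a quadric of dimension $j$ over $\mathbb Q$ is not a cylinder, the quadratic part of its equation has rank at least $j$. Indeed, a kernel of dimension 2 would contain a nonzero vector killed by the linear part.

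After rescaling and cutting $S$ into finitely many parts, we may assume two things. First, $S\subset[-1,1]^n$. Second, in suitable orthonormal coordinates, $S$ lies in the zero set of $\rho(\xi)=\xi_n-\psi(\xi')$, where $\psi$ has positive definite Hessian on a ball. Then no three points of $S$ are collinear, and on $S$
$$
|\partial_w\rho|+|\partial_w^2\rho|\ge c>0\qquad\text{for all unit vectors } w.\tag{1.3}
$$

Split $\mathcal E$ into $O(D^{n\varepsilon})$ *pieces* of diameter at most $D^{1-\varepsilon}$. From now on $X$ denotes one piece. A *slice* of $X$ is a set
$$
Y=\{x\in\mathbb Z^m:(x,Ux+v)\in X\}\subset[-D,D]^m,
$$
where $U$ is an integer matrix and $v\in\mathbb Z^{n-m}$. Lemmas 1 and 2 below pass at once from $X$ to its slices.

## (2). Determinant Lemmas

**Lemma 1.** *If $Z$ is a cylinder of bounded degree, then $X\cap Z$ is thin in $Z$. The polynomial can be taken with integer coefficients.*

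**Proof.** Let $j=\dim Z$ and choose $j$ coordinates that are algebraically independent on $Z$. Let $M_1,\dots,M_N$ be the monomials of degree at most $d$ in them, so that $N=\binom{d+j}j$.

Take orthonormal coordinates $(y,s)\in\mathbb R^{n-1}\times\mathbb R$ centered at a point of $D^{-1}X$, with the $s$-axis along $w$. By (1.3) and the Malgrange division theorem [H, §7.5], near the center we have
$$
M_i=A_i(y)+sB_i(y)\quad\text{on } S,
$$
with $A_i,B_i$ smooth. Treating the center and the frame as parameters, compactness makes the neighborhood and all derivative bounds uniform.

Put $b=3dL$ and replace $A_i,B_i$ by their Taylor polynomials of degree less than $b$. Since $D^{-1}X$ has diameter at most $D^{-\varepsilon}$, this gives polynomials $R_i$, of degree at most one in $s$, such that
$$
M_i=R_i+O(D^{-3d})\quad\text{on } D^{-1}X.
$$

In these coordinates $D^{-1}Z=Z'\times\mathbb C$, where $Z'$ has dimension $j-1$ and bounded degree. The restrictions of the $R_i$ to $D^{-1}Z$ therefore span a space of dimension $O(b^{j-1})$. Fix $d$ so large that this dimension is at most $N/2$.

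For $z_1,\dots,z_N\in X\cap Z$, the matrix $(M_i(z_l/D))$ is within $O(D^{-3d})$ of a bounded matrix of rank at most $N/2$. Hence
$$
\det(M_i(z_l))\ll D^{dN}D^{-3dN/2}.
$$
This determinant is an integer, so it is zero. Thus a nontrivial integer combination of the $M_i$ vanishes on $X\cap Z$. It does not vanish on $Z$. ∎

**Lemma 2.** *Let $Z$ be a variety of dimension $j\geq 1$ and bounded degree.*

*(a) We have $|X\cap Z|\ll D^{j-\frac12+\varepsilon}$. If $Z$ is a cylinder and $j\ge2$, then $|X\cap Z|\ll D^{j-\frac32+\varepsilon}$.*

*(b) If $Z$ is a quadric of dimension 3 over $\mathbb Q$ and is not a cylinder, then $|X\cap Z|\ll D^{2+\varepsilon}$.*

**Proof.** (a) If $\deg Z\ge2$, use (1.2). An affine subspace contains $O(D^{j-1})$ points of $X$, because each line contains at most two. The statement for cylinders then follows from Lemma 1.

(b) Project the span of $Z$ bijectively onto four of the coordinates. The quadratic part of the equation is nondegenerate on some plane spanned by bounded integer vectors. The points lie in $O(D^2)$ translates of this plane, and in each translate they lie on a conic with nonzero discriminant.

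Suppose such a conic contains five of the points. No three are collinear, so the conic is irreducible and is determined by them. It therefore has an integer equation with coefficients $D^{O(1)}$. Completing squares turns this equation into $u^2-\Delta v^2=M$, with $\Delta M\ne0$ and all quantities integers of size $D^{O(1)}$. The classical divisor bound in quadratic fields gives $O(D^\varepsilon)$ solutions. ∎

For a hypersurface of dimension $j\ge1$ and degree $k\ge2$, define
$$
\sigma=j+1\quad(k=2),\qquad\sigma=j+\tfrac32\quad(k\ge3).\tag{2.1}
$$

**Lemma 3.** *Let $G$ be a polynomial of degree $k\ge2$ in $j+1$ variables, and let $x_0$ be a nonsingular zero. Let $R_d$ be the space of polynomials of degree at most $d$ modulo $G$. Let $R_d(\mu)$ consist of the elements that vanish to order at least $\mu$ at $x_0$ along $\{G=0\}$. Then, as $d\to\infty$,*
$$
\sum_{\mu\ge1}\dim R_d(\mu)\ge(1-o(1))\,k\sigma\frac{d^{j+1}}{(j+1)!},\tag{2.2}
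$$
*uniformly in $G$ and $x_0$.*

**Proof.** Choose affine coordinates $(x,u)\in\mathbb C^j\times\mathbb C$ centered at $x_0$ such that
$$
G=u+G_2+\dots+G_k,
$$
with $G_l(x,u)$ homogeneous of degree $l$.

We may assume $G_2(x,0)\not\equiv0$. To see this, replace $G$ by $G+\lambda x_1^2$. The codimension of $R_d(\mu)$ in $R_d$ is the rank of a matrix of Taylor coefficients whose entries are polynomials in $\lambda$. Its rank at $\lambda=0$ is at most its generic rank.

Let $k\ge3$. Introduce a homogenizing variable $w$ and a variable $y$ of degree 2. Then $R_d$ is the degree $d$ part of
$$
\mathbb C[w,x,u,y]\Big/\Big(wu+G_2-y,\ \ w^{k-2}y+\sum_{l\ge3}w^{k-l}G_l\Big).
$$
Give $w,x_i,u,y$ the weights $0,1,2,3$. On the hypersurface, with $w=1$, each monomial vanishes at $x_0$ to order at least its weight. The parts of lowest weight in the two relations are
$$
wu+G_2(x,0),\qquad w^{k-3}\big(wy+G_3(x,0)\big).
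$$
The first is irreducible and does not divide the second, so they form a regular sequence. Let $R'$ be the quotient by these two polynomials. With $s$ recording degree and $t$ recording weight, its Hilbert series is
$$
H(s,t)=\frac{(1-s^2t^2)(1-s^kt^3)}{(1-s)(1-st)^j(1-st^2)(1-s^2t^3)}.
$$

A monomial basis of $R'_d$ spans $R_d$, by descending induction on the weight. Since $H(s,1)=(1-s^k)(1-s)^{-j-2}$, the two spaces have the same dimension, so these monomials are a basis of $R_d$. The left side of (2.2) is therefore at least their total weight. This is the coefficient of $s^d$ in
$$
\partial_tH(s,1)=\frac{1-s^k}{(1-s)^{j+2}}\Big(\frac{(j+2)s}{1-s}+\frac{s^2}{1-s^2}-\frac{3s^k}{1-s^k}\Big).
$$
The dominant pole is at $s=1$, with leading term $k(j+\frac52-\frac3k)(1-s)^{-j-2}$. Since $j+\frac52-\frac3k\ge j+\frac32$, this proves (2.2).

For $k=2$, omit $y$ and use the single relation $wu+G_2$. Then
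$$
H(s,t)=\frac{1-s^2t^2}{(1-s)(1-st)^j(1-st^2)},
$$
and the leading term of $\partial_tH(s,1)$ is $2(j+1)(1-s)^{-j-2}$. ∎

For $G=\sum c_\alpha x^\alpha$ and a box $\mathcal B=\prod_{l=1}^{j+1}[-B_l,B_l]$ with $1\le B_l\le D^2$, write
$$
\Pi=\prod_lB_l,\qquad T=\max_\alpha|c_\alpha|B^\alpha.
$$

**Lemma 4.** *Let $G\in\mathbb Z[x_1,\dots,x_{j+1}]$ be primitive and absolutely irreducible, of bounded degree $k\ge2$. Let $x_0$ be an integer zero of $G$. Let $q$ be squarefree, with $\nabla G(x_0)\not\equiv0$ modulo each prime factor of $q$. Suppose that*
$$
q^\sigma\ge D^\varepsilon\,\Pi\,T^{-1/k}.\tag{2.3}
$$
*Then the integer zeros $x\in\mathcal B$ with $x\equiv x_0\pmod q$ are thin in $\{G=0\}$.*

**Proof.** Let $P_d$ be the lattice of integer polynomials of degree at most $d$. By Gauss's lemma, $R=P_d/GP_{d-k}$ is free, say of rank $N$. Evaluate a basis of $R$ at $N$ of the given points, and let $\Delta\in\mathbb Z$ be the determinant. It suffices to show that $\Delta=0$ for a suitable bounded $d$. Put $E=d^{j+1}/(j+1)!$.

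Make the monomials orthogonal, with $\|x^\alpha\|=B^\alpha$. Then $P_d$ has covolume $\Pi^{\binom{d+j+1}{j+2}}$. Multiplication by $G$ on $P_{d-k}\otimes\mathbb R$ has all its singular values comparable to $T$. Indeed, after the substitution $x_l\mapsto B_lx_l$, the polynomial $G/T$ lies in a compact set of nonzero polynomials. Hence $R$ has covolume comparable to
$$
\Pi^{\binom{d+j+1}{j+2}-\binom{d-k+j+1}{j+2}}\,T^{-\binom{d-k+j+1}{j+1}}.
$$
Evaluation at a zero of $G$ in $\mathcal B$ is a functional of norm $O_d(1)$ on $R\otimes\mathbb R$. By Hadamard's inequality, for any $\delta>0$ and $d$ large,
$$
|\Delta|\ll_d\Pi^{(1+\delta)kE}\,T^{-(1-\delta)E}.\tag{2.4}
$$

If $q>1$, then $x_0$ is nonsingular. Choose a $\mathbb Z$-basis of $R$ adapted to the saturated sublattices $R\cap R_d(\mu)$. Let $\ell$ be a prime factor of $q$. By Hensel's lemma, on the zeros congruent to $x_0$ modulo $\ell$, one coordinate of $x-x_0$ is a power series over $\mathbb Z_\ell$ in the others. An element of $R\cap R_d(\mu)$ becomes a power series over $\mathbb Z_\ell$ with no terms of degree less than $\mu$. Its values at our points are therefore divisible by $\ell^\mu$. By Lemma 3,
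$$
\Delta\ne0\quad\Longrightarrow\quad|\Delta|\ge q^{(1-\delta)k\sigma E}.
$$
This also holds when $q=1$.

Together with (2.4), $\Delta\ne0$ would give $(q^\sigma T^{1/k}\Pi^{-1})^{1-\delta}\ll_d\Pi^{2\delta}$. This contradicts (2.3) when $\delta$ is small in terms of $\varepsilon$ and $j$. ∎

We would like to apply Lemma 4 repeatedly, until each residue class is reduced to boundedly many points. The obstacle is that a variety produced from a class modulo $q$ may be singular modulo $q$. The next lemma avoids this by choosing $q$ at random.

Fix a slice $Y\subset\mathbb Z^m$ with $m\le5$, and a number $0<\kappa<1$. Let $Z\subset\mathbb C^m$ be a variety over $\mathbb Q$ of dimension $j$, with $1\le j<m$. A *chart* of $Z$ consists of an integer affine map $\pi:\mathbb C^m\to\mathbb C^{j+1}$ and a box $\mathcal B$ as above, such that

- $\pi(Y\cap Z)\subset\mathcal B$;
- the closure of $\pi(Z)$ is a hypersurface $\{G=0\}$, with $G$ primitive and absolutely irreducible of degree $k\ge2$.

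The chart is *good* if
$$
\Pi\,T^{-1/k}\le D^{\kappa\sigma+\varepsilon}.\tag{2.5}
$$
A variety of positive dimension is *exceptional* if it is defined over $\mathbb Q$, is not a cylinder, and has no good chart.

Suppose $Z$ is exceptional and of bounded degree $k$. Then $k\ge2$, since rational affine subspaces are cylinders. A general linear map to $\mathbb C^{j+1}$ sends $Z$ to a hypersurface of the same degree, and we can choose such a map with bounded integer entries. With all $B_l\asymp D$ we have $T\gg D^k$, so $\Pi T^{-1/k}\ll D^j$. This chart is not good. Therefore
$$
j>\kappa\sigma\quad\text{for every exceptional variety of bounded degree.}\tag{2.6}
$$

**Lemma 5.** *Let $F\ne0$ be an integer polynomial of bounded degree. With at most $O(D^{(m-1)(\kappa+27\varepsilon)})$ exceptions, each zero of $F$ in $Y$ lies on an exceptional variety of bounded degree contained in $\{F=0\}$.*

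**Proof.** We may assume that $F$ is primitive. Let $\mathcal P$ be the set of primes in $[D^{1/L^2},2D^{1/L^2}]$. For $I\subset\mathcal P$ write $q_I=\prod_{\ell\in I}\ell$. Let $d(k)\ge k$ be a degree that suffices in Lemmas 1 and 4 for all varieties of degree at most $k$.

For each $Z$ that has a good chart, fix one such chart and a nonzero partial derivative $G'$ of $G$. Put $Z^\flat=Z\cap\{G'\circ\pi=0\}$. This is a proper algebraic subset of $Z$.

*Step 1: the families.* Let $x\in Y$ be a zero of $F$, and let $|I|\le2L^2$. Denote by $Y_I(x)$ the set of points of $Y$ congruent to $x$ modulo $q_I$. We define a family of varieties $\mathcal V_I(x)$ by induction on $|I|$. All choices are made to depend only on $I$ and $x\bmod q_I$.

1. Begin with the components of $\{F=0\}$ and all members of $\mathcal V_{I\setminus\{\ell\}}(x)$ for $\ell\in I$.
2. For each of these varieties $Z$ in which $Y_I(x)\cap Z$ is $d(\deg Z)$-thin, choose a polynomial that shows this. Add the components of its zero set in $Z$.
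3. Close the family under adding the components of $Z\cap Z'$ and of $Z^\flat$.

Each new variety in the last operation has smaller dimension than those it came from. So $\mathcal V_I(x)$ has boundedly many members, all of bounded degree.

There is a unique smallest member $Z_I(x)$ containing $x$. It satisfies $Z_I(x)\subset Z_{I\setminus\{\ell\}}(x)$. If it has a good chart, then $x\notin Z_I(x)^\flat$. Moreover, by the second operation,
$$
Z=Z_I(x)=Z_{I\setminus\{\ell\}}(x)\text{ for some }\ell\in I\quad\Longrightarrow\quad Y_I(x)\cap Z\text{ is not }d(\deg Z)\text{-thin in }Z.\tag{2.7}
$$

*Step 2: few primes are bad.* Fix $x$. Call $\ell\in I$ *bad* in either of two cases:

- $Z_{I\setminus\{\ell\}}(x)\ne Z_I(x)$;
- $Z_{I\setminus\{\ell\}}(x)$ has a good chart, the fixed one satisfies $T\le D^{11k}$, and $\ell$ divides $G'(\pi x)$.

List $\mathcal P$ in a random order $\ell_1,\ell_2,\dots$ and put $I_t=\{\ell_1,\dots,\ell_t\}$. Let $t_0=\lceil\kappa L^2\rceil+25L$, so that $t_0+L\le\kappa L^2+27L\le2L^2$.

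The decreasing sequence $Z_{I_t}(x)$ changes at most 5 times. So for some $t\in(t_0,t_0+L]$, the first case occurs for $\ell_t\in I_t$ with probability at most $5/L$.

In the second case, $G'(\pi x)$ is a nonzero integer of size $D^{O(1)}$ that is determined by $I_{t-1}$. It has boundedly many prime factors in $\mathcal P$. This case therefore has probability $O(1/|\mathcal P|)\le1/L$.

By symmetry, the expected number of bad primes in $I_t$ is at most $6t/L\le12L$. Hence at least half of the sets $I$ of size $t$ contain at most $24L$ bad primes.

*Step 3: the smallest member is a point or is exceptional.* Take such an $I$ and let $Z=Z_I(x)$. The product $q$ of the primes of $I$ that are not bad satisfies $q\ge D^{\kappa+\varepsilon}$. In particular, (2.7) applies. So $Z$ is defined over $\mathbb Q$ and, by Lemma 1, is not a cylinder.

Suppose $Z$ has a good chart. If $T>D^{11k}$, then (2.3) holds with modulus 1, because $\Pi\le D^{10}$. Otherwise $\pi x$ is nonsingular modulo each prime factor of $q$, and (2.3) follows from (2.5) and $\sigma\ge2$. In both cases, Lemma 4 composed with $\pi$ contradicts (2.7). Thus either $Z=\{x\}$ or $Z$ is exceptional.

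*Step 4: counting.* For a fixed $I$ with $|I|\le t_0+L$, the zeros of $F$ occupy $O(q_I^{m-1})$ classes modulo $q_I$, and $q_I\ll D^{\kappa+27\varepsilon}$. Each class contains boundedly many $x$ with $Z_I(x)=\{x\}$.

A zero $x$ that lies on none of the exceptional members of our families has $Z_I(x)=\{x\}$ for at least half of the sets $I$ of some size $t\in(t_0,t_0+L]$. Averaging over $I$ and summing over $t$ proves the lemma. ∎

## (3). Lattice Points on Dilates of $S$

**Proposition 1.** *If $n\ge4$, then $|\mathcal E|\ll D^{n-2+\varepsilon}$ for every $\varepsilon>0$.*

**Proof.** Fixing the last $n-4$ coordinates splits a piece $X$ into $O(D^{n-4})$ slices $Y\subset\mathbb Z^4$. By Lemma 1, each $Y$ lies in the zero set of a nonzero integer polynomial $F$ of bounded degree.

Apply Lemma 5 with $m=4$ and $\kappa=\frac23$. We have
$$
j\le\tfrac23\big(j+\tfrac32\big)\ \text{ for } j\le3,\qquad j\le\tfrac23(j+1)\ \text{ for } j\le2.
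$$
By (2.6), the only exceptional varieties that occur are components of $\{F=0\}$ that are quadrics and not cylinders. Lemma 2(b) applies to these. Hence $|Y|\ll D^{2+O(\varepsilon)}$. Summing over slices and pieces finishes the proof, since $\varepsilon$ can be taken arbitrarily small. ∎

With one more variable there is a power saving. Set
$$
\eta=\tfrac1{21}.
$$

**Lemma 6.** *Let $Y\subset\mathbb Z^5$ be a slice. Let $F$ be an absolutely irreducible integer polynomial of bounded degree at least 3. Then $F$ has $O(D^{3-\eta+O(\varepsilon)})$ zeros in $Y$.*

**Proof.** Let $V=\{F=0\}$ and apply Lemma 5 with $\kappa=\frac{3-\eta}4=\frac{31}{42}$. We have
$$
j\le\kappa\big(j+\tfrac32\big)\ \text{ for } j\le4,\qquad j\le\kappa(j+1)\ \text{ for } j\le2.
$$
Since $V$ is not a quadric, (2.6) shows that every exceptional $Z\subset V$ of bounded degree is a quadric of dimension 3. By Lemma 2(b), it suffices to show that
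$$
\#\{\text{exceptional quadrics } Z\subset V\text{ that meet } Y\}\ll D^{1-\eta+O(\varepsilon)}.\tag{3.1}
$$

*Step 1: exceptional quadrics have small height.* Such a $Z$ spans a hyperplane $\nu\cdot x=t$, with $\nu\in\mathbb Z^5$ primitive and $t\in\mathbb Z$. Every chart of $Z$ satisfies
$$
\Pi T^{-1/2}>D^{3-\eta}.\tag{3.2}
$$
We use two charts.

For the first, take a reduced basis $b_1,\dots,b_4$ of the lattice $\nu^\perp\cap\mathbb Z^5$, so that $\prod|b_l|\asymp|\nu|$. Use coordinates in this basis, centered at a point of $Y\cap Z$. They extend to an integer affine map on $\mathbb Z^5$, because the lattice is a direct summand. We may take $B_l=\max(1,CD/|b_l|)\ll D$, and then
$$
\Pi\ll D^4/|\nu|+D^3.
$$
The quadratic part of $G$ has a nonzero $3\times3$ minor, hence three nonzero entries in distinct rows and columns. This gives $T^3\gg(\Pi/D)^2$, and so $\Pi T^{-1/2}\ll\Pi^{2/3}D^{1/3}$. By (3.2),
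$$
|\nu|\ll D^{3\eta/2},\qquad|t|\ll D^{1+3\eta/2}.\tag{3.3}
$$

For the second chart, delete the first coordinate at which $\nu$ is nonzero, and call the remaining coordinates $y$. Take all $B_l=D$. Write the equation as
$$
G(y)=Q(y)+b\cdot y+c,
$$
with $Q$ a quadratic form. Now (3.2) gives $T<D^{2+2\eta}$. Thus the integer coefficients satisfy
$$
|Q|\ll D^{2\eta},\qquad|b|\ll D^{1+2\eta},\qquad|c|\ll D^{2+2\eta}.\tag{3.4}
$$

*Step 2: the directions.* Let $\mathcal H$ be the set of hyperplanes that contain a three-dimensional quadric lying in $V$. We claim that $\dim\mathcal H\le2$.

The hyperplanes containing a general 2-plane of $\mathbb C^5$ form a general plane in the dual $\mathbb P^5$. If $\dim\mathcal H\ge3$, one of them would belong to $\mathcal H$. The restriction of $F$ to a general 2-plane, which has degree $\deg F\ge3$, would then have a quadratic factor. This contradicts Bertini's irreducibility theorem.

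It follows that the directions $[\nu]\in\mathbb P^4$ shared by infinitely many members of $\mathcal H$ lie in an algebraic set of dimension at most 1 and bounded degree. By (3.3), there are $O(D^{3\eta})$ such vectors $\nu$. Every other $\nu$ gives boundedly many quadrics, for a total of $O(D^{15\eta/2})$.

*Step 3: one direction.* Fix $\nu$ and use $(y,t)$ as coordinates on $\mathbb C^5$. The polynomial $F(\cdot,t)$ is never identically zero. So the pairs $(t,[G])$, with $G$ a quadratic factor of $F(\cdot,t)$, form a bounded number of points and irreducible curves of bounded degree. On each of these curves $t$ is nonconstant. Fix one curve $\Gamma$.

Suppose first that $[Q]$ is not constant on $\Gamma$. Then the ratio of some two coefficients of $Q$ is not constant. Each choice of these two integers leaves boundedly many points of $\Gamma$. By (3.4), we get $O(D^{4\eta})$ exceptional quadrics.

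Suppose next that $[Q]$ is constant. There are then $O(D^{2\eta})$ choices for the integer form $Q$. Fix one, and normalize $G$ along $\Gamma$ to have quadratic part $Q$. Then $b$ and $c$ are functions on $\Gamma$.

It cannot happen that $b$ is affine in $t$ while $c$ is a polynomial of degree at most 2 in $t$. If it did, $Q(y)+b(t)\cdot y+c(t)$ would be a quadratic polynomial vanishing on a four-dimensional subset of $V$, hence on $V$. So one of the following holds:

- some map $(t,b_l)$ sends $\Gamma$ to a plane curve of degree at least 2;
- the map $(t,t^2,c)$ sends $\Gamma$ to a nonplanar space curve, which has degree at least 3.

By (3.3) and (3.4), the relevant integer points have size $O(D^{1+2\eta})$ in the first case and $O(D^{2+3\eta})$ in the second. In both cases (1.2) leaves $O(D^{\frac23+\eta+O(\varepsilon)})$ values of $t$.

Collecting the cases, the left side of (3.1) is
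$$
\ll D^{15\eta/2}+D^{3\eta}\big(D^{4\eta}+D^{2\eta}D^{\frac23+\eta+O(\varepsilon)}\big)\ll D^{\frac23+6\eta+O(\varepsilon)}.
$$
Since $\frac23+6\eta=1-\eta$, this proves (3.1). ∎

**Proposition 2.** *Let $n\ge5$ and $\varepsilon>0$. There is a set $\mathcal E_0\subset\mathcal E$ with*
$$
|\mathcal E_0|\ll D^{n-2-\eta+\varepsilon}
$$
*such that $\mathcal E\setminus\mathcal E_0$ is covered by $O(D^\varepsilon)$ quadrics $\{P=0\}$. Each $P$ has integer coefficients of size $D^{O(1)}$ and Hessian of rank at least $n-1$.*

**Proof.** It suffices to treat one piece $X$. By Lemma 1 with $Z=\mathbb C^n$, it is covered by boundedly many irreducible hypersurfaces $V$ of bounded degree.

Suppose $V$ is a cylinder or is not defined over $\mathbb Q$. Then $X\cap V$ is thin in $V$, so it has $O(D^{n-\frac52+\varepsilon})$ points by Lemma 2(a). We put them in $\mathcal E_0$.

Suppose $V$ is a quadric over $\mathbb Q$ and is not a cylinder. Its Hessian has rank at least $n-1$. If $X\cap V$ is 2-thin, we again put it in $\mathcal E_0$. Otherwise these points determine the equation of $V$ up to a scalar, and Cramer's rule gives an integer equation with coefficients $D^{O(1)}$.

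Finally, let $V=\{F=0\}$, with $F$ an absolutely irreducible integer polynomial of degree at least 3. For $n=5$, apply Lemma 6.

For $n>5$, Bertini's theorem shows that $F(x,Ux+v)$, as a polynomial in $x\in\mathbb C^5$, is absolutely irreducible of the same degree unless $(U,v)$ lies on a certain hypersurface of bounded degree. Choose a bounded integer matrix $U$ for which this excludes only a hypersurface of $v$.

There are $O(D^{n-6})$ nonempty excluded slices. Each has $O(D^{\frac72+\varepsilon})$ points, by the cylinder case of Lemma 2(a). Lemma 6 applies to the other $O(D^{n-5})$ slices. Thus $|X\cap V|\ll D^{n-2-\eta+O(\varepsilon)}$, and we put these points in $\mathcal E_0$ as well. ∎

## (4). $L^p$-Bounds for Quadrics and for General $S$

The quadrics in Proposition 2 vary with $D$, so we need an estimate that is uniform in their coefficients.

Let $\Lambda\subset\mathbb R^{2r}$ be a lattice. For a subspace $W$ spanned by lattice vectors, let $c(W)$ be the covolume of $W\cap\Lambda$ in $W$, with $c(0)=1$. Put $\alpha(\Lambda)=\max_Wc(W)^{-1}$. We use two standard facts from the geometry of numbers (see [E-M-M]):
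$$
c(W\cap W')\,c(W+W')\le c(W)\,c(W'),\tag{4.1}
$$
$$
\#\{v\in\Lambda:|v|\le s\}\ll s^{2r}\alpha(\Lambda)\qquad(s\ge1).\tag{4.2}
$$

**Lemma 7.** *Let $A$ be a nonsingular $r\times r$ integer matrix with entries $D^{O(1)}$. Put*
$$
\Lambda(t,R)=\{(h/R,\ R(tAh-m)):h,m\in\mathbb Z^r\}.
$$
*Then*
$$
\int_0^1\alpha(\Lambda(t,D))^{2/r}\,dt\ll D^\varepsilon.\tag{4.3}
$$

**Proof.** Let $\delta>0$ be small. Choose a prime $\ell\in[D^\delta,2D^\delta]$ that does not divide $\det A$. For $\dim W=j$, put
$$
\tilde c(W)=\ell^{(r+1)j(2r-j)}c(W).
$$
Let $\Phi(t,R)=\max_W\tilde c(W)^{-1}$, computed in $\Lambda(t,R)$. We claim that
$$
\frac1\ell\sum_{a=0}^{\ell-1}\Phi\Big(\frac{t+a}\ell,R\sqrt\ell\Big)^{2/r}\le2(2r+1)\,\Phi(t,R)^{2/r}.\tag{4.4}
$$

The lattice $\Lambda(\frac{t+a}\ell,R\sqrt\ell)$ is $\ell^{-1/2}$ times the sublattice of $\Lambda(t,R)$ given by $m+aAh\equiv0\pmod\ell$. The covolume of $W$ in it is therefore
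$$
c_a(W)=\ell^{\rho_a-j/2}c(W),
$$
where $\rho_a$ is the rank modulo $\ell$ of the map $(h,m)\mapsto m+aAh$ on $W\cap\Lambda(t,R)$.

We have $\max(0,j-r)\le\rho_a\le\min(j,r)$, so $|\rho_a-j/2|\le r/2$. For $a\ne a'$ the two maps have no common kernel modulo $\ell$, so $\rho_a+\rho_{a'}\ge j$. Thus at most one $a$ has $\rho_a<j/2$, and
$$
\frac1\ell\sum_ac_a(W)^{-2/r}\le2\,c(W)^{-2/r}.\tag{4.5}
$$

Each covolume changes by a factor at most $\ell^{r/2}$. So a subspace that attains one of the maxima on the left of (4.4) satisfies
$$
\tilde c(W)\le\ell^r\min\tilde c\qquad\text{in }\Lambda(t,R).
$$
There is at most one such subspace of each dimension. Indeed, for two distinct ones, (4.1) and the concavity of $j(2r-j)$ would give
$$
(\min\tilde c)^2\le\tilde c(W\cap W')\,\tilde c(W+W')\le\ell^{-2(r+1)}\tilde c(W)\,\tilde c(W')\le\ell^{-2}(\min\tilde c)^2.
$$
Applying (4.5) to these at most $2r+1$ subspaces proves (4.4).

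Integrate (4.4) over $t\in[0,1]$ and iterate at most $2/\delta$ times. This passes from $R=D$ to some $R\in[1,\sqrt\ell]$. There every nonzero lattice vector has length at least $\ell^{-1/2}$, so $\Phi\le\alpha\ll\ell^r$. Since $\alpha\le\ell^{(r+1)r^2}\Phi$, the integral in (4.3) is $O_\delta(\ell^{C(r)})$. Choosing $\delta$ small finishes the proof. ∎

**Proposition 3.** *Let $P$ be a quadratic polynomial with integer coefficients of size $D^{O(1)}$ and Hessian of rank $r\ge5$. Let $X_P$ be the set of its integer zeros in $[-D,D]^n$. Then*
$$
K_p(X_P)\ll D^{\frac{n-2}2-\frac np+\varepsilon}\qquad\text{for } p\ge\frac{2r}{r-4}.\tag{4.6}
$$

**Proof.** Take $\chi\in C_c^\infty(\mathbb R)$ with $1_{[-1,1]}\le\chi\le1$, and put
$$
\Theta_t(x)=\sum_{z\in\mathbb Z^n}\prod_i\chi(z_i/D)\,e^{2\pi i(tP(z)+x\cdot z)}.
$$
The Hessian is symmetric of rank $r$, so it has a nonsingular principal $r\times r$ submatrix $A$. Fix the other $n-r$ variables. Square the sum over the remaining $r$ variables, call the difference variable $h$, and apply Poisson summation. By (4.2), the square is
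$$
\ll D^r\sum_{|h|\ll D}\ \sum_{m\in\mathbb Z^r}\big(1+D|tAh-m|\big)^{-2r-1}\ll D^r\alpha(t),
$$
where $\alpha(t)=\alpha(\Lambda(t,D))$. Hence
$$
\|\Theta_t\|_\infty\ll D^n\min\big(1,D^{-r}\alpha(t)\big)^{1/2}.
$$

Convolution with $\Theta_t$ has norm at most 1 on $L^2$. Since $1-\frac2p\ge\frac4r$, the Riesz–Thorin theorem bounds its norm from $L^{p'}$ to $L^p$ by
$$
\|\Theta_t\|_\infty^{1-\frac2p}\ll D^{n-2-\frac{2n}p}\alpha(t)^{2/r}.
$$
The Fourier coefficients of $\int_0^1\Theta_t\,dt$ are nonnegative and equal 1 on $X_P$. Lemma 7 therefore gives
$$
\sum_{z\in X_P}|\hat g(z)|^2\le\int_0^1\langle\Theta_t*g,g\rangle\,dt\ll D^{n-2-\frac{2n}p+\varepsilon}\|g\|_{p'}^2.
$$
Duality gives (4.6). ∎

We can now prove the main result.

**Proposition 4.** *Let $n\ge6$ and $\varepsilon>0$. For $2\le p\le\infty$,*
$$
K_p(\mathcal E)\ll D^\varepsilon\Big(1+D^{\frac12(n-2-\frac1{21})(1-\frac{p_c}p)}+D^{\frac{n-2}2-\frac np}\Big).\tag{4.7}
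$$
*In particular, (0.3) holds.*

**Proof.** Let $p_1=\frac{2(n+43)}{n-1}$, and first take $p\ge p_1$. Decompose $\mathcal E$ by Proposition 2.

Each quadric has rank $r\ge n-1\ge5$. For $n\ge6$,
$$
\frac{2r}{r-4}\le2+\frac8{n-5}\le2+\frac{88}{n-1}=p_1.
$$
So Proposition 3 and the triangle inequality give the bound (0.3) for $\mathcal E\setminus\mathcal E_0$.

For $\mathcal E_0$, (1.1) gives the exponent $\frac12(n-2-\eta)(1-\frac{p_c}p)$, up to $\varepsilon$. Since $2n-(n-2)p_c=\frac4{n-1}$,
$$
\Big(\frac{n-2}2-\frac np\Big)-\frac{n-2-\eta}2\Big(1-\frac{p_c}p\Big)=\frac\eta{2p}\Big(p-p_c-\frac4{\eta(n-1)}\Big)=\frac\eta{2p}(p-p_1).
$$
This is nonnegative, which proves (0.3).

The two exponents agree at $p=p_1$. Hölder's inequality between $p_c$ and $p_1$ then gives the middle term of (4.7). The range $p\le p_c$ is (0.2). ∎

For $n=4,5$, Proposition 1 and (1.1) give the following bound, which is optimal at $p=\infty$.

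**Corollary 5.** *If $n\ge4$ and $p\ge p_c$, then $K_p(\mathcal E)\ll D^{\frac{n-2}2(1-\frac{p_c}p)+\varepsilon}$.*

**Remark.** Let $S$ be the unit sphere. By pigeonholing, there are arbitrarily large $D$ with $|\mathcal E|\gg D^{n-2}$. The polynomial with all coefficients equal to 1 has modulus $\gg|\mathcal E|$ for $|x|<c/D$. Hence
$$
K_p(\mathcal E)\gg D^{\frac{n-2}2-\frac np},
$$
and the exponents in (0.3) and (0.4) cannot be lowered.

Next let $S=\{(y,|y|^2):|y|\le1\}$ and $D=N^2$ with $N$ an integer. Then $\mathcal E$ contains the points $(Nw,|w|^2)$ for $w\in\mathbb Z^{n-1}$, $|w|\le N$. The sum over these points has modulus $\gg N^{n-1}$ on a set of measure $\gg N^{-n-1}$. Hence
$$
K_p(\mathcal E)\gg D^{\frac{n-1}4(1-\frac{p_c}p)}.
$$
Thus no term of (0.5) can be lowered. In particular, for general $S$ the bound (0.3) fails when $p<\frac{2(n-1)}{n-3}$.
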